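\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hcentering,vcentering,total={5.9in,8.4in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NS}{\mathbb{S}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\FL}{\mathcal{FL}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\lng}{\mathrm{long}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Rat}{Rat}
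\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Spaces of stabilized Legendrian cables and unknots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the homotopy type of Legendrian embedding spaces below the maximal Thurston--Bennequin invariant. Stabilizing a sufficiently positive cable multiplies its embedding space by a space of pairs of coprime polynomials. For cable knots this holds in an explicit range. For cable links and positive Seifert fibered links it holds for any number of stabilizations, provided that one cable component stays maximal. This extends the formulas of Fern\'andez and Min. We also treat every Legendrian unknot in the standard contact $3$-sphere: with $k$ positive and $l$ negative stabilizations, the embedding space is equivalent to the product of $\U(2)$ and the space of based rational maps of degree $\min(k,l)$. It follows that there are non-contractible loops and spheres of Legendrian knots in the standard contact $3$-sphere that are formally contractible.
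\end{abstract}

\maketitle

\section{Introduction}

Legendrian unknots, torus knots and sufficiently positive cables have been classified up to isotopy \cite{EF,EH1,EH3,CEM}. The topology of the corresponding components of the space of Legendrian embeddings is known in far fewer cases. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP2} computed it for unknots with $\tb+|\rot|=-1$ and for max-$\tb$ $(n,n)$-torus links. Fern\'andez and Min \cite{FM} then treated sufficiently positive cables and positive Seifert fibered links, always with maximal $\tb$. For unknots, torus knots and their iterated cables in these families, the inclusion into the space of formal Legendrian embeddings is injective on homotopy groups. In particular, the loops of K\'alm\'an \cite{Ka} are already non-trivial formally \cite{FMP1}. The following problem is Question~1.1 of \cite{FM}.

\begin{question}\label{q:main}
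Can a $j$-sphere of Legendrian embeddings in a contact $3$-manifold, $j\geq1$, be formally contractible without being contractible?
\end{question}

Some things are known about other components. Mart\'inez-Aguinaga \cite{MA} found families of smooth knots that cannot be made Legendrian. A result of Fern\'andez, announced in \cite{FM}, says that the space of long positive torus knots with stabilizations of both signs is not equivalent to its smooth counterpart. To our knowledge, the homotopy type was not known for any stabilized non-trivial knot, or for any unknot with stabilizations of both signs.

In this article we remove the max-$\tb$ hypothesis in many cases, and we answer Question~\ref{q:main} affirmatively. The picture behind the results is that stabilizations behave like points moving in a surface. Points of the same sign may collide, and points of opposite signs may not.

\subsection{Main results}

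For a Legendrian link $\Lambda$, let $\L(\Lambda)$ be its path component in the space of parametrized Legendrian embeddings. In $(\NS^3,\xi_\std)$ we have $\L(\Lambda)\simeq\U(2)\times\L_\lng(\Lambda)$, where long embeddings have a prescribed initial point and velocity. We write $S^{k,l}L$ for the result of stabilizing $L$ positively $k$ times and negatively $l$ times. For $X=\C$ or $X=\C^*$, set
\[
\Poly_{k,l}(X)=\left\{(f,g):\begin{array}{l} f,g\in\C[w]\text{ are monic and coprime, }\deg f=k,\ \deg g=l,\\ \text{and all their roots lie in }X\end{array}\right\}.
\]
Thus $\Rat_k=\Poly_{k,k}(\C)$ is the space of based rational maps of degree $k$ studied by Segal \cite{Se}. Division with remainder gives $\Poly_{k,l}(\C)\simeq\Rat_{\min(k,l)}$. Also, $\Poly_{k,0}(\C^*)\simeq\NS^1$ for $k\geq1$, and $\Poly_{1,1}(\C^*)\simeq\NS^1\times(\NS^1\vee\NS^1)$.

\subsubsection{Legendrian cables}
Let $L$ be a null-homologous Legendrian knot in a tight contact manifold $(M,\xi)$, and suppose that $t=\tb(L)$ is maximal in its knot type. Let $p\geq1$ and $q$ be coprime and \emph{sufficiently positive}, meaning that $q/p>t+1$. The standard cable $L_{p,q}$ is a ruling curve of slope $q/p$ on the boundary of a standard neighborhood of $L$. Put
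\[
\delta=\min\{p,\;q-p(t+1)\}.
\]

\begin{theorem}\label{thm:cables}
With this notation, the following hold.
\begin{itemize}
\item[(i)] If $k+l<\delta$, then
\[
\L(S^{k,l}L_{p,q})\simeq\L(L_{p,q})\times\Poly_{k,l}(\C^*).
\]
\item[(ii)] Let $\Lambda$ consist of one or more parallel copies of $L_{p,q}$, possibly together with $L$. Replace each component $\Lambda_i$ by $S^{k_i,l_i}\Lambda_i$, leaving at least one copy of $L_{p,q}$ unchanged, and call the result $\Lambda'$. For all such $k_i,l_i\geq 0$,
\[
\L(\Lambda')\simeq\L(\Lambda)\times\prod_i\Poly_{k_i,l_i}(\C^*).
\]
\end{itemize}
Both statements remain true after adding further Legendrian components outside the standard neighborhood of $L$.
\end{theorem}

The equivalences are satellite maps. For $p\geq2$ and $M=\NS^3$, we can combine (i) with \cite[Theorem~1.7]{FM}, which says that $\L_\lng(L_{p,q})\simeq\L_\lng(L)\times\NS^1$. This gives a recursive formula whose case $k=l=0$ is theirs.

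\begin{corollary}\label{cor:knots}
In $(\NS^3,\xi_\std)$, if $p\geq2$ and $k+l<\delta$, then
\[
\L(S^{k,l}L_{p,q})\simeq\U(2)\times\L_\lng(L)\times\NS^1\times\Poly_{k,l}(\C^*).
\]
In particular, let $T_{p,q}$ be the max-$\tb$ torus knot with $2\leq p<q$. If $k+l<p$, then $\L(S^{k,l}T_{p,q})\simeq\U(2)\times\NS^1\times\Poly_{k,l}(\C^*)$.
\end{corollary}

\subsubsection{Legendrian Seifert fibered links}
Consider a positive torus link together with none, one or both of the cores of the Heegaard splitting on which it lies. The max-$\tb$ embedding spaces of these links are determined in \cite[Theorem~1.9]{FM}.

\begin{corollary}\label{cor:seifert}
Let $\Lambda$ be the max-$\tb$ representative of such a link. Stabilize its components arbitrarily, the $i$-th one by $S^{k_i,l_i}$, leaving one component of the torus link unchanged. The embedding space of the resulting link is equivalent to $\L(\Lambda)\times\prod_i\Poly_{k_i,l_i}(\C^*)$.
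\end{corollary}

\subsubsection{Legendrian unknots}
The basic computation is the following. Part (i) covers every Legendrian unknot, by \cite{EF}. Its case $\min(k,l)=0$ is due to \cite{FMP2}.

\begin{theorem}\label{thm:unknots}
Let $k,l\geq0$.
\begin{itemize}
\item[(i)] If $U\subset(\NS^3,\xi_\std)$ is the unknot with $\tb=-1$, then
$\L(S^{k,l}U)\simeq\U(2)\times\Rat_{\min(k,l)}$.
\item[(ii)] If $Z\subset J^1\NS^1$ is the zero section, then the quotient of $\L(S^{k,l}Z)$ by the rotations of the base circle is equivalent to $\Poly_{k,l}(\C^*)$.
\end{itemize}
\end{theorem}

\subsubsection{Formally contractible families}
Let $\FL(\Lambda)$ be the component of $\Lambda$ in the space of formal Legendrian embeddings.

\begin{corollary}\label{cor:formal}
In $(\NS^3,\xi_\std)$ the following hold.
\begin{itemize}
\item[(i)] For $3\leq p<q$, the kernel of $\pi_1\L(S^{1,1}T_{p,q})\to\pi_1\FL(S^{1,1}T_{p,q})$ contains a non-abelian free group.
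\item[(ii)] For the unknot with $\tb=-5$ and $\rot=0$, the map $\pi_j\L\to\pi_j\FL$ has infinite kernel for $j=2,3$. The same holds for $S^{j,j}U$ in degree $j$, for every even $j\geq2$.
\item[(iii)] For $1\leq k<p<q$, the space $\L_\lng(S^{k,0}T_{p,q})$ is not equivalent to the space of long smooth $(p,q)$-torus knots.
\item[(iv)] Connected sum with $S^{1,1}U$ is not injective on $\pi_2\L_\lng(S^{2,2}U)$.
\end{itemize}
\end{corollary}

Parts (i) and (ii) answer Question~\ref{q:main}. Parts (iii) and (iv) give negative answers to Questions~1.12 and~1.13 of \cite{FM}. Part (iii) applies already to the once-stabilized right-handed trefoil.

\subsubsection{Method}
We identify the space of unknots with the space of all characteristic foliations on a Seifert disk, convex or not. We then deform this space onto foliations given by forms $\operatorname{Re}(fg\,dw)$, where the roots of $f$ and $g$ play the role of positive and negative saddles.

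Several ideas come from earlier work. The passage from unknots to disks, and the use of microfibrations in convex surface theory, come from \cite{FMP2}. The study of non-convex foliations through Lyapunov functions and Legendrian polygons follows Eliashberg and Mishachev \cite{EM}. In particular, Lemma~\ref{lem:reduce} is modeled on their search for an allowable singular point, and our refilling operation is a parametric substitute for the Giroux--Fuchs elimination lemma. The slope count in Lemma~\ref{lem:slopes} is that of Etnyre and Honda \cite{EH1,EH3}. The idea of controlling a family of surfaces through a curve of maximal twisting is taken from \cite{FM}.

\subsection*{Further questions}
Some bound is needed in Theorem~\ref{thm:cables}(i). For $L=U$ and $p=1$ we have $\delta=1$, and Theorem~\ref{thm:unknots}(i) shows that the formula fails for $k+l=1$. We do not determine the homotopy type for cable knots with $k+l\geq\delta$, nor for negative torus knots.

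\subsection{Notation and conventions}
Contact structures are positive and cooriented. An \emph{equivalence} is a weak homotopy equivalence, \emph{contractible} means weakly contractible, and fibrations are Serre fibrations. Spaces of objects that are fixed near a closed set carry the direct limit of the $C^\infty$-topologies. We write $Y\hq G$ for a homotopy quotient.

\subsection*{Outline}
Section~\ref{sec:convex} collects the tools. Section~\ref{sec:disk} computes the space of tight foliations of a disk. Theorem~\ref{thm:unknots} is proved in Section~\ref{sec:spaces}, Theorem~\ref{thm:cables} in Section~\ref{sec:cables}, and Corollary~\ref{cor:formal} in Section~\ref{sec:formal}.

\section{Convex surfaces}\label{sec:convex}

\subsection{Convex surface basics}
A contact form restricts to a $1$-form $\beta$ on an oriented surface. We direct the characteristic foliation by the field $v$ with $\iota_v\omega=\beta$, where $\omega$ is an area form. At a zero of $\beta$ the divergence of $v$ is nonzero, and its sign is the \emph{sign} of the zero. A \emph{connection} is a non-constant orbit converging to zeros at both ends.

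We call $\beta$ \emph{finite} if its zeros have finite multiplicity. Each zero is then topologically a node, a saddle-node or a saddle. A positive zero has $i\leq2$ incoming orbits and index $1-i$, and the same holds for negative zeros and outgoing orbits. Non-finite forms have infinite codimension, so every open set of forms is equivalent to its subset of finite forms.

We call $\beta$ \emph{Morse--Smale} if its zeros are non-degenerate and it has no closed orbits or saddle connections. Then $G_+$ denotes the graph formed by the sources and the stable manifolds of the positive saddles.

We use the following results.
\begin{itemize}
\item[(C1)] (Giroux \cite{Gi1,Gi2}; see \cite{GM} for families.) The characteristic foliation determines the germ of a contact structure. A finite foliation of a sphere with no closed orbits is convex if and only if no connection runs from a negative zero to a positive one. A path of foliations divided by a fixed multicurve is realized by an isotopy in any neighborhood of the convex surface. In the Morse--Smale case, the positive region $R_+$ retracts onto $G_+$. In a tight manifold a convex sphere has a connected dividing set, and other convex surfaces have no contractible dividing curves.
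\item[(C2)] (\cite{Gi2}, or \cite{Co,Ho2}.) If all convex spheres $C^\infty$-close to a sphere $S$ have connected dividing set, then a neighborhood of $S$ is tight. Indeed, a thin neighborhood is a finite stack of bypass attachments between such spheres, and these bypasses are trivial.
\item[(C3)] (Honda \cite{Ho1}.) A tight solid torus with two longitudinal dividing curves is a standard neighborhood of a Legendrian knot, and that knot maximizes twisting among the Legendrian cores. A tight solid torus with dividing slope at least $1$ contains a Legendrian core of twisting $1$.
\item[(C4)] (\cite{El,EM,FMP2}.) On a Darboux ball and on a standard solid torus, the space of tight contact structures fixed near the boundary is contractible. Tight structures on $\NS^3$ form one isotopy class. The group $\U(2)$ is equivalent to the contactomorphism group of $\NS^3$ and, through its action, to $\L(U)$.
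\item[(C5)] (Hatcher \cite{Ha1,Ha2}.) The group of diffeomorphisms of a solid torus fixing the boundary is contractible. The space of embeddings isotopic to its core is equivalent to $\NS^1$, through reparametrization. The space of long smooth unknots is contractible.
\end{itemize}
The space of contact embeddings of a standard solid torus is equivalent to the space of their Legendrian cores \cite[Section~3]{FM}.

We say that $\beta$ is \emph{positive Liouville} on a compact set $N$ if $d(e^g\beta)>0$ on $N$ for some function $g$. Negative Liouville is defined similarly. These are open conditions.

\begin{lemma}\label{lem:liouville}
Let $N$ be a compact planar surface containing no closed orbit and only positive zeros. Then $\beta$ is positive Liouville on $N$. If $N$ is a disk, the converse holds.
\end{lemma}

\begin{proof}
We need $g$ with $\dv v+v(g)>0$ on $N$. If there is none, the Hahn--Banach theorem gives a probability measure $\nu$ on $N$ with $\int v(g)\,d\nu=0$ for all $g$ and $\int\dv v\,d\nu\leq0$. The first condition says that $\nu$ is invariant. By Poincar\'e recurrence and the Poincar\'e--Bendixson theorem, $\nu$ is supported on the zeros. This contradicts the second condition. The converse follows from Stokes' theorem.
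\end{proof}

The next lemma is a version of the lemma on Legendrian polygons in \cite[Section~2]{EM}.

\begin{lemma}\label{lem:cycles}
The foliation of a disk or sphere in a tight manifold has no closed orbit. If it is finite, then no simple closed curve is a union of connections between zeros of a single sign, whatever the directions of these connections.
\end{lemma}

\begin{proof}
A closed orbit would be a Legendrian unknot with $\tb=0$. Suppose that $C$ is a curve as in the statement, say with positive zeros. By Lemma~\ref{lem:liouville} we may assume $d\beta>0$ near $C$. By (C1), the contact structure near $C$ is then $\ker(dt+\beta)$. Round the corners of $C$ and push one regular arc slightly sideways. This gives a smooth simple curve along which $\int\beta=0$ and $\int|\beta|$ is arbitrarily small. Its Legendrian lift is closed and lies near $C$. Since the contact planes are transverse to $\partial_t$, the lift is an unknot with $\tb=0$. This contradicts the Thurston--Bennequin inequality.
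\end{proof}

Now let a sphere $S$ meet a Legendrian unknot $c$ transversely at two points $o,\bar o$. Suppose that its foliation is Morse--Smale, that $G_+$ is a tree, and that no separatrix contains $o$ or $\bar o$. Join the backward half-orbits of $o$ and $\bar o$ by the path in $G_+$ between their sources. The \emph{winding} of $S$ is the isotopy class of this arc, relative to its endpoints and its directions there. Windings differ by full turns about $o$. The dividing circle can be chosen to pass through $o$ and $\bar o$, with both of its arcs parallel to this one.

\begin{lemma}\label{lem:winding}
Suppose that $\NS^3$ is tight and $\tb(c)=-1$. Then the winding is determined by the smooth pair $(S,c)$ and the contact framing along $c$. In particular, it agrees for nearby contact structures.
\end{lemma}

\begin{proof}
The sphere cuts the exterior of $c$ into two solid tori. Each has two dividing curves, and each such curve meets a meridian of $c$ once. They are the exteriors of Legendrian unknots $c_1,c_2$ with $c=c_1\#c_2$, so $\tb(c_1)+\tb(c_2)=\tb(c)-1=-2$ by \cite{EH2}. Hence $\tb(c_1)=\tb(c_2)=-1$. A full turn of the winding changes the dividing slope of each solid torus by one, so only one winding is possible.
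\end{proof}

\subsection{Microfibrations and open covers}
We need three facts from homotopy theory.
\begin{itemize}
\item[(H1)] A Serre microfibration with contractible fibers is a fibration and an equivalence \cite[Lemma~2.2]{We}. The projection of an open subset of a product is a microfibration.
\item[(H2)] Let $Y_a\subset Y$ be open sets indexed by a poset. Suppose that for each $y\in Y$ the subposet $\{a:y\in Y_a\}$ is contractible. For a finite chain $\sigma$ put $Y_\sigma=\bigcap_{a\in\sigma}Y_a$. Then $\operatorname{hocolim}_\sigma Y_\sigma\to Y$ is an equivalence \cite[Theorem~A.3.1]{Lu}.
\item[(H3)] Let $E\to B$ be a surjective fibration and $B'\to B$ a map. If $E\times_BB'\to E$ is an equivalence, then so is $B'\to B$, since the two maps have the same homotopy fibers.
\end{itemize}
Simplicial approximation turns (H2) into the following statement. Any map from a finite complex to $Y$ can be homotoped, and the complex subdivided, so that each vertex has a label $a$, its closed star maps into $Y_a$, and the labels of each simplex form a chain. If a subposet satisfies the hypothesis of (H2) over a subspace, the same is true for maps of pairs.

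\section{Tight foliations of a disk}\label{sec:disk}

Fix $n\geq1$, a sphere $S\subset\NS^3$, and a circle $L\subset S$ separating it into disks $D$ and $\bar D$. Take coordinates $(\varphi,r)$ on $S$ near $L=\{r=0\}$. Fix a contact form $\alpha_0$ near $L$ whose foliation on $S$ is directed by the gradient of $(r^2-1)\cos n\varphi$. Then $L$ is Legendrian with $\tb=-n$, and it carries $n$ sources and $n$ sinks. The foliation is symmetric near $L$ under a reflection of $S$ that exchanges $D$ and $\bar D$. Its index along the boundary of a slightly smaller disk is $1-n$.

Identify $D$ with the unit disk in $\C$, and let $o$ be its center. Fix a circle $c$ meeting $S$ transversely at $o$ and at its mirror image $\bar o$, such that $L\cup c$ is a Hopf link. We treat two cases together.
\begin{itemize}
\item For $X=\C$, let $\PP_X$ be the space of tight contact forms on $\NS^3$ equal to $\alpha_0$ near $L$. Put $D_X=\Int D$, and ignore all mention of $o$ and $c$ below.
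\item For $X=\C^*$, require in addition that $c$ is Legendrian with $\tb=-1$. Put $D_X=\Int D\setminus\{o\}$.
\end{itemize}
Let $\T_X$ be the set of restrictions to $D$ of elements of $\PP_X$. A small change of a restriction extends, through a collar of $D$ whose fiber over $o$ lies in $c$, to a small change of the contact form. By Gray stability, $\T_X$ is therefore open among the forms on $D$ that are standard near $L$, and $\PP_X\to\T_X$ is a microfibration.

\begin{theorem}\label{thm:foliations}
There is an equivalence $\T_X\simeq\coprod_{k+l=n-1}\Poly_{k,l}(X)$. On the component indexed by $(k,l)$, the indices of the positive interior zeros add up to $-k$.
\end{theorem}

\subsection{Markings}
A \emph{polygon} is a disk $N\subset D_X$ with a sign and with $2m$ convex corners, $m\geq0$. For $m\geq1$ its sides are labeled alternately as \emph{entrances} and \emph{exits}. It is a \emph{bigon} if $m=1$ and \emph{elliptic} if $m=0$.

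The polygon is \emph{adapted} to $\beta$ if $v$ crosses each closed entrance inwards and each closed exit outwards. For an elliptic polygon we require $v$ to point outwards if the sign is positive and inwards if it is negative. The index of $v$ on an adapted polygon is $1-m$.

A \emph{marking} $\N$ is a finite, possibly empty, set of disjoint polygons. Let $e(\N)$ be the number of elliptic ones. We say that $\N$ \emph{carries} $\beta$ if
\begin{itemize}
\item its polygons are adapted to $\beta$ and contain all interior zeros, and
\item $\beta$ is Liouville on each polygon, with the sign of that polygon.
\end{itemize}
This is an open condition. Write $\N<\N'$ if $\N\neq\N'$ and each polygon of $\N$ lies in the interior of a polygon of $\N'$ of the same sign. If both carry $\beta$, then additivity of the index shows that each elliptic polygon of $\N'$ contains one of $\N$. Hence $e(\N')\leq e(\N)$.

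Suppose that $\beta$ is given outside the interiors of the polygons, is adapted to them, and has no zeros there except on $L$. Let $\Fill(\N,\beta)$ be the space of its extensions that are carried by $\N$. We call these \emph{fillings}. Let $\Fill^0(\N,\beta)$ be the subspace of fillings with no zeros in the bigons.

An elliptic polygon can be filled with a single node. Any other polygon can be filled with $m-1$ non-degenerate saddles of the required sign, with no connections between them. Their stable manifolds then form a tree on the set of entrances, and for $m\geq2$ any given entrance can be made a leaf of this tree. Alternatively, we can first draw an orbit from a given entrance point to a given exit point, and then fill the two halves with saddles. Finally, in a thin collar of a side we can insert any holonomy supported in the interior of that side.

Write $N\to N'$ if an orbit leaves $\Int N$ and next enters the interior of a polygon at $N'$. We allow $N'=N$.

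\begin{lemma}\label{lem:fill}
\begin{itemize}
\item[(i)] The spaces $\Fill(\N,\beta)$ and $\Fill^0(\N,\beta)$ are contractible.
\item[(ii)] If the relation $\to$ has a cycle, then some filling has a closed orbit and has only saddles in the non-elliptic polygons.
\item[(iii)] Let $N$ be adapted and not elliptic, and let $x$ be a point whose whole orbit lies in $N$. No loop in $N$ that winds around $x$ consists of points that all leave $N$ in forward time. The same holds in backward time.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix a filling $\beta_*$ and a function $g_*$ witnessing its Liouville property. For a compact family of fillings $\beta_y$, choose such functions $g_y$ continuously by a partition of unity. Then
\[
\frac{(1-s)e^{g_y}\beta_y+se^{g_*}\beta_*}{(1-s)e^{g_y}+se^{g_*}},\qquad s\in[0,1],
\]
contracts the family through fillings. On a bigon the index is zero, so the nowhere vanishing extensions form a contractible space. They are Liouville by Lemma~\ref{lem:liouville}, since a closed orbit would enclose a zero.

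(ii) Take a shortest cycle, and join the point of entry to the point of exit by an orbit in each of its polygons.

(iii) The exit time is continuous where it is finite. So the flow would homotope the loop into a single exit, avoiding $x$.
\end{proof}

\subsection{Markings without elliptic polygons}

\begin{proposition}\label{prop:realize}
A form that is standard near $L$ and is carried by a marking with $e(\N)=0$ belongs to $\T_X$.
\end{proposition}

\begin{proof}
\emph{Step 1: a filtration.} A closed orbit encloses total index $1$, while every polygon has index at most $0$. So $\beta$ has no closed orbit outside the polygons, and by Lemma~\ref{lem:fill}(ii) the relation $\to$ has no cycle. By the Poincar\'e--Bendixson theorem, every half-orbit either converges to a node on $L$ or eventually stays in one polygon. Thus the sources on $L$, the maximal invariant sets of the polygons, and the sinks on $L$ form a Morse decomposition.

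By \cite{Con} there is a smooth function $h$ on $D$ that takes distinct constant values on these sets and has $dh(v)>0$ elsewhere. We take it minimal on the sources of $L$ and maximal on the sinks, and arrange that $h(o)$ is a regular value. No regular level set has a closed component. Otherwise $h$ would have an interior extremum, and a nearby level curve would contradict Lemma~\ref{lem:fill}(iii).

Choose regular values that separate the critical values and include $h(o)$. Double the sublevel sets across $L$ to get subsurfaces $U_0\subset\dots\subset U_r$ of $S$. The zeros in each layer $D\cap(U_i\setminus U_{i-1})$ have a single sign. The components of each layer are disks.

\emph{Step 2: the other hemisphere.} Extend the foliation over $\bar D$ so that it is Morse--Smale there and leaves each $U_i$ transversely. We do this by placing in the mirror image of each layer only non-degenerate saddles, of the sign \emph{opposite} to that of the layer. We also keep the separatrices away from $\bar o$. Choose a contact germ along $S$ that induces this foliation and equals $\alpha_0$ near $L$.

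\emph{Step 3: tightness.} Consider a nearby convex foliation of $S$. It has no closed orbits, by the argument of Step~1, so we may take it to be Morse--Smale. We may also take it to be standard near $L$, because this does not change which sources are joined by $G_+$. We claim that $G_+$ meets each component of each $U_i$ in a connected set.

This is clear for $U_0$. For the inductive step, let $D'$ be the hemisphere on which the $i$-th layer has positive zeros. The other half of the layer contains no sources. The components of $U_i$ correspond bijectively to those of $U_i\cap D'$. Moreover, $U_i\cap D'$ retracts onto the union of $U_{i-1}\cap D'$ and the stable manifolds of the zeros of the layer. These stable manifolds lie in $G_+$, which proves the claim.

Hence $R_+$ is connected. The positive zeros off $L$ have total index $1-n$, by the choice of signs in Step~2. So $\chi(R_+)=n+(1-n)=1$, and $R_+$ is a disk. By (C2), a thin slab around $S$ with convex boundary is tight. Capping it with two balls gives a tight sphere. This proves the case $X=\C$.

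\emph{Step 4: the puncture.} Choose the germ so that $c$ is Legendrian near $o$ and $\bar o$. Near these points, use a contact vector field tangent to $c$ to define the product structure of the slab. Take the two boundary spheres Morse--Smale, with no separatrix through the punctures.

The points $o$ and $\bar o$ lie on the same boundary circle of some $U_i$. By Step~3, for both spheres the arc defining the winding lies in $U_i$. It therefore lies in the disk bounded by that circle, and the two windings agree.

Remove standard neighborhoods of the two arcs of $c$ from the slab. What remains is a tight solid torus with the same dividing set as for an $I$-invariant slab, namely two longitudinal curves. By (C3), the slab with its arcs is the $I$-invariant one. We can thus cap it with the two halves into which a convex sphere cuts $(\NS^3,U)$. The resulting unknot has $\tb=-1$, and a diffeomorphism fixed on the slab takes it to $c$.
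\end{proof}

\subsection{Thin markings}
Call $\N$ \emph{safe} for $\beta$ if, for every $\beta'$ near $\beta$, the marking carries $\beta'$ and $\Fill(\N,\beta')\subset\T_X$. This is an open condition on $\beta$.

Let $\beta\in\T_X$ be finite. Let $K_{\max}$ be the finite graph whose vertices are the interior zeros and whose edges are the connections in $D_X$ between zeros of equal sign. It is a forest by Lemma~\ref{lem:cycles}. All its subgraphs will be assumed to contain every vertex. A positive component of a subgraph is \emph{closed} if every incoming orbit of its vertices is one of its edges. For negative components use outgoing orbits. If a new edge produces a closed component, then the component at one of its ends was already closed. So adding edges does not increase the number of closed components.

\begin{lemma}\label{lem:thin}
Every neighborhood of a subgraph $K\subset K_{\max}$ contains a marking that is safe for $\beta$ and has one polygon around each component of $K$. The elliptic polygons correspond to the closed components.
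\end{lemma}

\begin{proof}
Let $K_0$ be a component, say positive. Choose a disk neighborhood $V\subset D_X$ of $K_0$ that contains no other zero or connection. By Lemma~\ref{lem:cycles} and the Poincar\'e--Bendixson theorem, $K_0$ is the maximal invariant subset of $V$.

By \cite{WY}, $K_0$ has arbitrarily small isolating blocks $N$ with corners, whose sides are transverse to $v$. They are cut out by two functions that are monotone along orbits in $V$. So an orbit cannot leave $N$ and return without leaving $V$, and this persists under small perturbations. We may take $N$ connected. It is a disk, because a hole would have positive index and no zeros. It is Liouville by Lemma~\ref{lem:liouville}. By the index count, it is elliptic exactly when $K_0$ is closed.

It remains to prove safety. Let $\alpha\in\PP_X$ restrict to $\beta$. Choose small balls $B^\pm$ on the two sides of $D$ with $B^\pm\cap D=V\subset\partial B^\pm$, disjoint from $L$ and $c$. Orient their boundaries $\Sigma^\pm$ as $V$. Perturb $\Sigma^\pm$ away from $V$ so that the foliations are finite and have no connection from a negative zero to a positive one. This is possible since $V$ contains no negative zeros. By (C1) both spheres are convex. Their positive regions contain $K_0$, and hence contain $N$ if $N$ is small.

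We claim that, for small $N$, no orbit on $\Sigma^\pm$ leaves $N$ and returns, even after a sufficiently small perturbation. Otherwise a limit of returning segments would be a broken orbit from $K_0$ to $K_0$ that leaves $V$. It would lie in $R_+$, which is backward invariant, so its zeros would be positive. This contradicts Lemma~\ref{lem:cycles}.

Now take any filling of $N$, and join it to $\beta$ by a path of fillings $\beta_s$. The resulting foliations of $\Sigma^\pm$ have no closed orbits, by the claim. By Lemma~\ref{lem:liouville} they are Liouville on $R_+$, so they are divided by the original dividing sets. Choose contact germs along $D$ that induce $\beta_s$ and agree with $\alpha$ outside a small neighborhood of $N$. By (C1), these germs extend over $B^+$ and over $B^-$ by paths of contact forms that start at $\alpha$ and agree with it near the rest of $\Sigma^\pm$. Using $\alpha$ outside the balls, we get a path of contact forms on $\NS^3$. By Gray stability it lies in $\PP_X$.

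The balls for different components are disjoint, so all polygons can be refilled at once. The properties of $\Sigma^\pm$ that we used persist for forms near $\alpha$, so the marking is safe.
\end{proof}

Let $\T^j\subset\T_X$ be the open set of forms carried by some marking with $e\leq j$. By Lemma~\ref{lem:thin}, the union of the $\T^j$ contains every finite form, so it is equivalent to $\T_X$.

\begin{lemma}\label{lem:poset}
If $\beta\in\T^j$ is finite, then the poset of markings with $e\leq j$ that are safe for $\beta$ is contractible.
\end{lemma}

\begin{proof}
For a marking $\N$ carrying $\beta$, let $K(\N)$ be the subgraph of edges that lie in its polygons. This is monotone in $\N$. The invariant set of an elliptic polygon is a nested intersection of disks, so it is connected. A non-elliptic polygon contains no closed component of $K(\N)$: apply Lemma~\ref{lem:fill}(iii) to the boundary of a small block around such a component. Hence $K(\N)$ and $K_{\max}$ have at most $e(\N)$ closed components. In particular the poset is non-empty.

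Given finitely many of its elements, use Lemma~\ref{lem:thin} to choose a safe marking $\mathbf T(K)$ around every subgraph $K$, starting with the largest subgraphs. We can arrange that $\mathbf T$ is monotone and that $\mathbf T(K(\N))\leq\N$ for each of the given markings. Then
\[
\N\ \geq\ \mathbf T(K(\N))\ \leq\ \mathbf T(K_{\max})
\]
contracts the given finite subposet inside the whole poset.
\end{proof}

\subsection{Removing elliptic polygons}

\begin{lemma}\label{lem:reduce}
Suppose that $\N$ carries $\beta$, has no bigons, and has $e(\N)\geq1$. If $\Fill(\N,\beta)\subset\T_X$, then $\beta$ is carried by a marking with fewer elliptic polygons.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:cycles} and~\ref{lem:fill}(ii), the relation $\to$ has no cycle. Say that a positive elliptic polygon $E$ \emph{captures} an entrance if the backward orbit of every interior point of that side reaches $E$ before entering the interior of any other polygon. Negative elliptic polygons capture exits in the same way, in forward time. Call $E$ \emph{looped} if it captures two sides of one polygon of the opposite sign.

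\emph{Step 1: some elliptic polygon is not looped.} Suppose that $E$ captures two sides of a polygon $Q$ of the opposite sign. Two orbit segments from $E$ to these sides cut off a disk $\Omega$ outside $E$ and $Q$. Its boundary contains $s\geq1$ whole sides of $Q$ of the type opposite to the captured ones. Counting tangencies shows that $v$ has index $s$ on $\Omega$. So $\Omega$ contains an elliptic polygon $E'$.

If $E'$ is looped too, its two orbit segments cannot leave $\Omega$, and the polygon they reach is either $Q$ or lies in $\Omega$. The new disk $\Omega'$ thus lies in the simply connected set $\Omega\cup Q$ and does not contain $E'$. It contains fewer elliptic polygons than $\Omega$, so this process stops.

Let $E$ be a polygon that is not looped. Reversing time and signs if necessary, assume that it is positive.

\emph{Step 2: merging.} Suppose that $E$ captures an entrance of a positive polygon $R$, and that the orbit segments from $E$ to the interior of this side avoid $o$. Trim the two corners of this side along orbits. Take the union of the trimmed polygon, of $E$, and of the strip of orbits between them. Tilt the two edges of the strip so that $v$ crosses them outwards, and smooth the boundary there. We obtain an adapted positive polygon, disjoint from the others, with one entrance fewer than $R$. It is not elliptic, since $R$ has at least two entrances. It is Liouville by Lemmas~\ref{lem:liouville} and~\ref{lem:cycles}. Replacing $E$ and $R$ by it proves the lemma in this case.

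\emph{Step 3: the remaining case is impossible.} Now $E$ captures at most one entrance of each negative polygon. It captures no entrance of a positive polygon, except possibly a single \emph{special} one that is met by the orbit of $o$. In particular, every exit is adjacent to an entrance that is not captured. Each such entrance contains an open set of \emph{good} points. These are the points whose backward orbit misses $o$ and, without meeting $E$, next enters another polygon or converges to a source on $L$.

We construct a filling. Put one node in each elliptic polygon. Treat the other polygons in order, from downstream to upstream, and trace the stable separatrices of all positive saddles backwards as we go. When we reach a polygon, finitely many of these separatrices arrive at its exits. Fill it with saddles, so that the special entrance, if it belongs to this polygon, is crossed by exactly one stable separatrix. Insert holonomy along each exit so that the arriving separatrices pass close to a corner and cross a non-captured entrance. Then insert holonomy along the entrances so that all the separatrices being traced pass through good points. The one exception is the separatrix at the special entrance, which we send through $o$.

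The result lies in $\T_X$, and we may assume it is Morse--Smale. If there is no special entrance, the source of $E$ is an isolated vertex of $G_+$. This gives a closed dividing curve on $D$, contradicting (C1).

If there is a special entrance, the source of $E$ is a leaf of $G_+$ and its only edge passes through $o$. Realize the filling by an element of $\PP_X$ that is Morse--Smale on $\bar D$, with no separatrix through $\bar o$. Perturb it in two ways, so that this edge passes to the left or to the right of $o$. In both cases the arc defining the winding runs from $o$ back to the source of $E$, and then follows the edge past $o$. The two arcs agree from there on. So the two windings differ by a full turn, contradicting Lemma~\ref{lem:winding}.
\end{proof}

\begin{proposition}\label{prop:induction}
For $j\geq1$ the inclusion $\T^{j-1}\subset\T^j$ is an equivalence.
\end{proposition}

\begin{proof}
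Let $\beta_y$, $y\in Y$, be a disk in $\T^j$ with boundary in $\T^{j-1}$. By Lemma~\ref{lem:poset} and (H2), after a homotopy we can triangulate $Y$ and label its vertices by markings with the following properties. Each label is safe over the closed star of its vertex. The labels of a simplex form a chain. All labels have $e\leq j$, and those on $\partial Y$ have $e\leq j-1$.

Let $\N_\tau$ be the largest label of a simplex $\tau$, and call $\tau$ \emph{high} if $e(\N_\tau)=j$. The high simplices form a subcomplex disjoint from $\partial Y$. For $y\in\tau$ put
\[
F_\tau(y)=\Fill^0(\N_\tau,\beta_y)\ \text{ if $\tau$ is high},\qquad F_\tau(y)=\Fill(\N_\tau,\beta_y)\ \text{ otherwise}.
\]

We check that $F_{\tau'}(y)\subset F_\tau(y)$ when $y$ lies in a face $\tau'$ of $\tau$. A filling of $\N_{\tau'}$ lies in $\T_X$, so it has no closed orbits. It is therefore a filling of $\N_\tau$, by Lemma~\ref{lem:liouville}. Suppose that $\tau$ is high. Both markings then have $j$ elliptic polygons, so every elliptic polygon of $\N_{\tau'}$ lies in an elliptic polygon of $\N_\tau$. By additivity of the index, a bigon of $\N_\tau$ contains only bigons of $\N_{\tau'}$. This gives the inclusion.

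Over each simplex, the spaces $F_\tau(y)$ form a microfibration with contractible fibers, and so do the spaces $\Fill(\N_\tau,\beta_y)$. By (H1) and induction over skeleta, we can choose a continuous family $\beta'_y\in F_\tau(y)$ and a homotopy from $\beta_y$ to $\beta'_y$ in $\Fill(\N_\tau,\beta_y)$, constant over $\partial Y$. This homotopy stays in $\T^j$. If $\tau$ is not high, then $\beta'_y\in\T^{j-1}$ by definition. If $\tau$ is high, the same follows from Lemma~\ref{lem:reduce}, applied to $\N_\tau$ with its bigons deleted.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:foliations}}
By Proposition~\ref{prop:induction} we have $\T_X\simeq\T^0$. Let $\mathcal S$ be the space of triples $(f,g,u)$ of the following kind. The polynomials $f,g$ are monic and coprime, with roots in $D_X$ and $\deg f+\deg g=n-1$. The function $u\colon\Int D\to\C^*$ is smooth, and the form
\[
\operatorname{Re}(ufg\,dw)
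\]
is the standard one near $L$. A root of multiplicity $d$ is a zero of index $-d$, so the prescribed germ of $u$ at the boundary has winding number zero. Thus $u$ is a contractible choice, and $\mathcal S\simeq\coprod_{k+l=n-1}\Poly_{k,l}(X)$.

Say that a marking with $e=0$ carries $(f,g,u)$ if it is adapted to this form, the roots of $f$ lie in positive polygons, and the roots of $g$ lie in negative polygons. Each root has arbitrarily small adapted polygons around it: rescale one adapted to the homogeneous leading term. So the markings carrying a given triple form a non-empty, downward directed poset.

For a chain $\sigma$ of markings with $e=0$, let $\mathcal S_\sigma\subset\mathcal S$ and $\T_\sigma\subset\T^0$ be the subsets carried by all members of $\sigma$. By Proposition~\ref{prop:realize}, such markings are safe for every form they carry. Lemma~\ref{lem:poset} and (H2) now give
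\[
\operatorname{hocolim}_\sigma\mathcal S_\sigma\simeq\mathcal S,\qquad\operatorname{hocolim}_\sigma\T_\sigma\simeq\T^0 ,
\]
where for the second equivalence we pass to finite forms.

Let $\N$ be the smallest member of $\sigma$. Let $\mathcal O_\sigma$ be the space of forms on the complement of the interiors of its polygons that are standard near $L$, have no zeros off $L$, and are adapted to all members of $\sigma$. Restriction gives microfibrations
\[
\mathcal S_\sigma\longrightarrow\mathcal O_\sigma\longleftarrow\T_\sigma,
\]
which are natural in $\sigma$. A fiber of the right map is $\Fill(\N,\beta)$. Indeed, every filling lies in $\T_X$ by Proposition~\ref{prop:realize}, and is then carried by the larger markings by Lemmas~\ref{lem:liouville} and~\ref{lem:cycles}. A point in a fiber of the left map consists of $m-1$ unordered roots in each polygon with $m$ entrances, together with an extension of $u$, whose boundary values have winding number zero. Both fibers are contractible. By (H1), the two homotopy colimits are equivalent, and the equivalence respects the index sums. \qed

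\section{Legendrian embedding spaces}\label{sec:spaces}

\subsection{From contact forms to foliations}

\begin{proposition}\label{prop:restrict}
The restriction map $\PP_X\to\T_X$ is an equivalence.
\end{proposition}

\begin{proof}
By (H1) it suffices to contract a compact family in the fiber over $\beta$. In a collar of $D$, write a form as $\beta_t+u\,dt$ with $\beta_0=\beta$. The contact condition along $D$ is
\[
u\,d\beta+\beta\wedge(du-\dot\beta)>0,
\]
which is linear in $(u,\dot\beta)$. So the possible germs along $D$ form a convex set. The germs along $c$ that are given near $o$ and make $c$ Legendrian with $\tb=-1$ form a contractible space. By Moser's method, deformations of these germs extend to deformations inside the fiber. We may therefore assume that the family is constant near $D$, or near $D\cup c$ if $X=\C^*$.

If $X=\C$, choose a small ball around $D$ with standard convex boundary. The family then varies only on the complementary ball, and it contracts by (C4).

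If $X=\C^*$, choose a small solid torus $O$ around $D\cup c$. We can take its boundary convex and containing a Legendrian meridian of $c$ with twisting $-1$. By tightness the dividing curves are essential and not meridional. Hence there are two of them, and they are longitudes. By (C3), $O$ is a standard neighborhood of a Legendrian unknot whose $\tb$ is at least $\tb(c)=-1$, and so equal to $-1$. The complement of $O$ is thus a standard solid torus, and (C4) applies again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unknots}}
Put $n=k+l+1$ and $G=\Diff^+(\NS^3)$.

(i) Let $\mathcal H$ be the space of pairs $(\xi,\iota)$, where $\xi$ is a tight structure on $\NS^3$ and $\iota$ is a germ along $L$ of a contact embedding of $\ker\alpha_0$ into $\xi$, with $\iota(L)$ unknotted. We compute $\mathcal H\hq G$ in two ways.

First, $G$ acts transitively on the structures $\xi$, with stabilizer equivalent to $\U(2)$ by (C4). So $\mathcal H\hq G$ is equivalent to the quotient by $\U(2)$ of the space of Legendrian unknots with $\tb=-n$. This is the space of long ones. Second, $G$ acts transitively on the smooth germs $\iota$, with contractible stabilizer by (C5). So $\mathcal H\hq G\simeq\PP_\C$.

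Now apply Proposition~\ref{prop:restrict} and Theorem~\ref{thm:foliations}. The rotation number is the difference between the index sums of the positive and negative zeros. Thus the component of $S^{k,l}U$ corresponds to $\Poly_{k,l}(\C)$ or to the homeomorphic space $\Poly_{l,k}(\C)$.

(ii) Add to the data a parametrized $\xi$-Legendrian unknot $\gamma$ with $\tb=-1$, such that $(\iota(L),\gamma)$ is smoothly isotopic to $(L,c)$. Call the new space $\mathcal H'$. The circle acts on it by reparametrizing $\gamma$.

Fixing $\iota$ as before, $\mathcal H'\hq G$ is equivalent to a space that fibers over the space of smooth embeddings isotopic to $c$ in $\NS^3\setminus L$, with fiber equivalent to $\PP_{\C^*}$. By (C5), the base is equivalent to one orbit of the circle. Hence $\mathcal H'\hq(G\times\NS^1)\simeq\PP_{\C^*}$.

On the other hand, fix $\xi=\xi_\std$. By (C4) we may restrict $\gamma$ to the $\U(2)$-orbit of the great circle $\gamma_0=\NS^3\cap\R^2$. Reparametrizing $\gamma_0$ is the action of $\SO(2)\subset\U(2)$. So $\mathcal H'\hq(G\times\NS^1)$ is equivalent to the quotient by $\SO(2)$ of the space of Legendrian cores of $\NS^3\setminus\gamma_0$ with $\tb=-n$.

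Write points of $\NS^3$ as $x+iy$ with $x,y\in\R^2$, and put $a=x/|y|$ and $b=y/|y|$. Then
\[
x\cdot dy-y\cdot dx=|y|^2\bigl(2a\cdot db-d(a\cdot b)\bigr).
\]
This identifies $\NS^3\setminus\gamma_0$ with $J^1\NS^1$, equivariantly for $\SO(2)$, and takes $i\gamma_0$ to the zero section. We conclude as in (i). \qed

\medskip
For $n=1$ the proof shows that the space of all oriented Legendrian cores of $J^1\NS^1$ with twisting zero is contractible modulo rotation.

\section{Legendrian cables}\label{sec:cables}

\subsection{Spaces of solid tori}
Put $m=q-pt$, so that $m>p$ and $\delta=\min\{p,m-p\}$. If $\lambda$ is the contact framing of $L$ and $\mu$ is the meridian, then $L_{p,q}$ has class $p\lambda+m\mu$. Its twisting relative to the cabling torus is $-m$. We use the model
\[
W=\{(\theta,y,z):(py/m)^2+z^2\leq1\}\subset(J^1\NS^1,\ker(dz-y\,d\theta)),
\]
whose boundary is ruled by Legendrian curves of class $p\lambda+m\mu$. The rotations in $\theta$ and the dilations $d_s(\theta,y,z)=(\theta,sy,sz)$ are contact maps.

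A \emph{solid torus} in $M$ will mean an embedding of $W$, modulo the rotations in $\theta$ and about the core. It has an oriented core and a framing. A \emph{standard torus} is a contact embedding of $W$, modulo the rotations in $\theta$. We say that $N'\subset\Int N$ is \emph{concentric} in $N$ if it is smoothly isotopic in $N$ to a dilation of $N$.

\begin{lemma}\label{lem:nested}
\begin{itemize}
\item[(i)] Let $N$ be standard and $A\subset\Int N$ compact. The space of standard tori that are concentric in $N$ and contain $A$ in their interior is contractible.
\item[(ii)] Let $N'$ be standard. The space of standard tori in which $N'$ is concentric is contractible.
\end{itemize}
The same statements hold for smooth solid tori.
\end{lemma}

\begin{proof}
By the last remark of Section~\ref{sec:spaces}, the space of all concentric standard tori in $W$ is contractible. By contact isotopy extension, a sphere of such tori has the form $\phi_y\circ d_{1/2}$, where $\phi_y$ is a null-homotopic family of compactly supported contactomorphisms of $\Int W$.

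For (i), choose $s_0<1$ so that $d_{s_0}(W)$ contains $A$ and the support of the null-homotopy in its interior. Enlarge the tori through $\phi_y\circ d_s$, $s\in[1/2,s_0]$, and then contract $\phi_y$.

For (ii), let $[\iota_y]$ be a sphere of tori around $N'$. Choose a slightly larger standard torus $[\iota]$ around $N'$ that lies inside all of them. Normalize $\iota_y$ so that $\iota_y^{-1}\iota(0,0,0)$ has $\theta=0$. Then $\iota=\iota_y\phi_yd_{1/2}$, with $\phi_y$ as above. Deform $\iota_y$ to $\iota_y\phi_y$, which does not change its image, and then shrink it to $\iota$.

The smooth statements follow in the same way from (C5).
\end{proof}

Call the framing of a null-homologous knot \emph{maximal} if it is the contact framing of a max-$\tb$ representative.

\begin{lemma}\label{lem:slopes}
Let $Y\subset M$ be a solid torus with maximal framing $\lambda$, and let $m>p\geq1$ be any coprime integers. Suppose that $\partial Y$ contains a Legendrian curve $\rho$ of class $p\lambda+m\mu$ with twisting $-r<0$ relative to $\partial Y$. Suppose also that some contact vector field near $\rho$ is transverse to $\partial Y$. Then $r\geq m$.

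If $r<m+\min\{p,m-p\}$, then $Y$ is the intersection of a decreasing sequence of concentric standard tori, and $\Int Y$ is the union of an increasing sequence of them.
\end{lemma}

\begin{proof}
Push $\partial Y$ slightly to either side, using the contact vector field near $\rho$. Perturb the new torus to be convex, keeping it fixed near the copy of $\rho$. By tightness it has $2i$ dividing curves of some class $b\lambda+a\mu$ with $b\geq1$. By (C3) and maximality, $a\leq b-1$. Counting intersections with $\rho$ gives
\[
r\geq i(bm-ap).
\]
If $b=1$ and $a=0$, then $bm-ap=m$. If $b=1$ and $a<0$, then $bm-ap\geq m+p$. If $b\geq2$, then $bm-ap\geq b(m-p)+p\geq m+(m-p)$. Thus $r\geq m$.

Under the stronger hypothesis, we must have $i=b=1$ and $a=0$. By (C1) and (C3), a further small isotopy makes the torus the boundary of a standard torus.
\end{proof}

Any Legendrian knot with negative twisting relative to a framing lies on a germ of annulus that induces this framing and has a transverse contact vector field. So the lemma recovers the fact that $L_{p,q}$ has maximal $\tb$ \cite{EH3,CEM}: a cable with larger twisting could be stabilized to one with $0<r<m$.

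\subsection{Thickenings}
Let $\gamma$ be a Legendrian knot in an open set $O\subset M$. Let $\Th^{\sm}(\gamma,O)$ be the space of solid tori in $O$ with maximal framing that contain $\gamma$ in their interior as a smooth oriented core. It is contractible, by the smooth case of Lemma~\ref{lem:nested}(ii) applied to small neighborhoods of $\gamma$. Let $\Th(\gamma,O)$ be the corresponding space of standard tori.

\begin{proposition}\label{prop:tether}
Let $Y_0$ and $\rho$ satisfy the hypotheses of Lemma~\ref{lem:slopes} with $r=m$. Suppose that $\gamma\subset\Int Y_0$ is a smooth core, that $\rho\cap O=\emptyset$, and that $Y_0\setminus\rho\subset O$. Then $\Th(\gamma,O)$ is contractible.
\end{proposition}

\begin{proof}
Consider the embeddings $Y$ of $W$ that agree with $Y_0$ near $\rho$ and satisfy $\gamma\subset\Int Y$ and $Y\setminus\rho\subset O$. Let $\mathcal Y$ be the component of $Y_0$ in this space. Let $\Pi^{\sm}$ be the space of pairs $(N,Y)\in\Th^{\sm}(\gamma,O)\times\mathcal Y$ with $N\subset\Int Y$, and let $\Pi$ be its analogue with $N$ standard.

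Both spaces project to $\mathcal Y$ by microfibrations, with fibers $\Th^{\sm}(\gamma,\Int Y)$ and $\Th(\gamma,\Int Y)$. The first fiber is contractible. By Lemma~\ref{lem:slopes}, the second is an increasing union of spaces as in Lemma~\ref{lem:nested}(i), so it is contractible too. Hence $\Pi\to\Pi^{\sm}$ is an equivalence.

By isotopy extension, $\Pi^{\sm}\to\Th^{\sm}(\gamma,O)$ is a surjective fibration. Its pullback to $\Th(\gamma,O)$ is $\Pi$. The result follows from (H3).
\end{proof}

A \emph{companion} of $\gamma$ in $O$ is a solid torus $N\subset O$ that is smoothly isotopic in $M$ to the standard neighborhood of $L$ and contains $\gamma$ in its interior as a smooth cable of class $p\lambda+m\mu$. Let $\E^{\sm}(\gamma)$ be the space of companions, and $\E(\gamma)$ the space of standard ones.

\begin{lemma}\label{lem:companion}
If $\tb(\gamma)>\tb(L_{p,q})-\delta$, then $\E(\gamma)\to\E^{\sm}(\gamma)$ is an equivalence.
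\end{lemma}

\begin{proof}
We work over one component of $\E^{\sm}(\gamma)$. Choose a solid torus $Y_0$, concentric in a companion from this component, with $\gamma\subset\partial Y_0$. We can arrange that $\partial Y_0$ has a transverse contact vector field near $\gamma$. Let $\mathcal Y$ be the component of $Y_0$ among embeddings in $O$ that agree with it near $\gamma$.

Consider the pairs $(Y,N)$ with $Y\in\mathcal Y$ concentric in $N\subset O$, where $N$ is either smooth or standard. In both cases the projection to $\mathcal Y$ is a microfibration with contractible fibers. For standard $N$ this holds because Lemma~\ref{lem:slopes} exhibits the fiber as an increasing union of spaces as in Lemma~\ref{lem:nested}(ii). The two spaces of pairs are therefore equivalent. In the smooth case the projection to $N$ is a fibration onto the chosen component, so (H3) applies.
\end{proof}

\begin{proposition}\label{prop:thick}
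If $\gamma$ has a companion in $O$ and $\tb(\gamma)>\tb(L_{p,q})-\delta$, then $\Th(\gamma,O)$ is contractible.
\end{proposition}

\begin{proof}
Consider the pairs $(N',N)$ with $N'\in\Th^{\sm}(\gamma,O)$, $N\in\E^{\sm}(\gamma)$ and $N'\subset\Int N$. Call this space $\Pi_0$. Let $\Pi_1$ be its analogue with $N'$ standard, and $\Pi_2$ its analogue with both tori standard.

We first show that $\Pi_2\to\Pi_0$ is an equivalence. Let $N$ be a standard companion and $\rho\subset\partial N$ a ruling curve. Since $\gamma$ is smoothly parallel to $\rho$, there is a solid torus $Y_0\subset N$ with core $\gamma$ that is tangent to $\partial N$ along $\rho$ and otherwise lies in $\Int N$. Give it the maximal framing $\lambda'$. On $\partial Y_0$ the curve $\rho$ has class $\lambda'+m\mu'$ and twisting $-m$, and the dilation field of $N$ is transverse to $\partial Y_0$ near $\rho$. Since $m>1$, Proposition~\ref{prop:tether} shows that $\Th(\gamma,\Int N)$ is contractible. By (H1) we get $\Pi_2\simeq\E(\gamma)$, and likewise $\Pi_0\simeq\E^{\sm}(\gamma)$. Now apply Lemma~\ref{lem:companion}.

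Next we show that $\Pi_2\to\Pi_1$ is an equivalence. Both spaces fiber over $\Th(\gamma,O)$, by contact isotopy extension. The fibers over $N'$ consist of the standard, respectively smooth, companions of $\gamma$ that contain $N'$. Let $\gamma'$ be the Legendrian core of $N'$. It is smoothly isotopic to $\gamma$ in $N'$ and has maximal $\tb$. A contact isotopy shrinks $N'$ into any neighborhood of $\gamma'$, so the fibers are equivalent to $\E(\gamma')$ and $\E^{\sm}(\gamma')$. Lemma~\ref{lem:companion} applies again.

It follows that $\Pi_1\to\Pi_0$ is an equivalence. Applying (H3) to the surjective fibration $\Pi_0\to\Th^{\sm}(\gamma,O)$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cables}}
Let $\Lambda$ be a Legendrian link with a max-$\tb$ component $\Lambda_1$, and let $\Lambda'$ be obtained by replacing $\Lambda_1$ with $\gamma=S^{k,l}\Lambda_1$. Let $O$ be the complement of the other components.

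Replace $\L(\Lambda)$ by the equivalent space $\widehat\L$ in which the first component is thickened to a contact embedding $\iota$ of $W$, disjoint from the others. Let $\mathcal Q$ be the space of Legendrian embeddings $\eta$ in $\Int W$ that are isotopic to $S^{k,l}Z$ and have $\theta(\eta(0))=0$. By Theorem~\ref{thm:unknots}(ii) and dilation, $\mathcal Q\simeq\Poly_{k,l}(\C^*)$.

Replacing $\iota$ by $\iota\circ\eta$ defines the satellite map
\[
\widehat\L\times\mathcal Q\longrightarrow\L(\Lambda').
\]
It is a fibration, by contact isotopy extension. A point in the fiber over $\Lambda'$ is determined by $\iota$, and the condition on $\eta(0)$ fixes the rotation of $\iota$. So this fiber is a non-empty union of components of $\Th(\gamma,O)$. The satellite map is therefore an equivalence whenever $\Th(\gamma,O)$ is contractible.

Part (i) now follows from Proposition~\ref{prop:thick}.

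For (ii), let $\rho$ be the unchanged copy of $L_{p,q}$. We stabilize the other components one at a time, inside small neighborhoods, and apply Proposition~\ref{prop:tether} at each step. If $\Lambda_1=L$, let $Y_0$ be the solid torus bounded by the cabling torus, dented inwards to avoid the other copies of the cable. If $\Lambda_1$ is a copy of $L_{p,q}$, let $Y_0$ be a thin solid torus around $\Lambda_1$, extended along an annulus until its boundary reaches $\rho$, and avoiding the other components. In this case $\rho$ has class $\lambda'+m\mu'$ with respect to the contact framing $\lambda'$ of $\Lambda_1$. In both cases $\rho$ has twisting $-m$ relative to $\partial Y_0$, and we can choose the germ of $\partial Y_0$ along $\rho$ to have a transverse contact vector field.

Additional components outside the standard neighborhood of $L$ only change the open set $O$. \qed

\medskip
Corollary~\ref{cor:seifert} follows from the same argument. The Heegaard torus bounds standard neighborhoods of both cores, and the unchanged component is a sufficiently positive standard cable of each of them.

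\section{Formal Legendrian embeddings}\label{sec:formal}

A formal Legendrian knot is a smooth embedding together with a homotopy of its derivative, through nowhere vanishing fields, to a field tangent to $\xi$. In $\NS^3$ the tangent bundle and $\xi_\std$ are compatibly trivial. So $\FL$ fibers over the space of smooth knots, and the fiber is made of components of the homotopy fiber of the map of free loop spaces induced by $\NS^1\subset\NS^2$; compare \cite{FMP1}. For long knots, free loops are replaced by based loops. The splitting of the $\U(2)$ factor is compatible with the inclusion $\L\subset\FL$.

\subsection{Proof of Corollary~\ref{cor:formal}}
We use the facts that the space of smooth $(p,q)$-torus knots is equivalent to $\SO(4)$ and that the space of long ones is equivalent to $\NS^1$. They are due to Hatcher; see \cite[Section~3.3]{FM}.

(i) The fundamental group of the fiber described above is an extension of abelian groups, so $\pi_1\FL$ is solvable. By Corollary~\ref{cor:knots}, $\pi_1\L$ contains a free group of rank two. Its intersection with the kernel is a non-trivial normal subgroup of it, and so is free and non-abelian.

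(ii) By (C5), the space of long formal unknots has $\pi_j\cong\pi_{j+2}(\NS^2)$, which is finite for $j\geq2$. By Theorem~\ref{thm:unknots} it is enough to show that the relevant homotopy groups of $\Rat_d$ are infinite. The resultant is a fiber bundle $\Rat_d\to\C^*$. Let $F_d$ be its fiber, so that $\pi_j\Rat_d=\pi_jF_d$ for $j\geq2$.

For $d=2$, translate so that $f=w^2-a$, and write $g-f=bw+c$. This gives $F_2\simeq\{c^2-ab^2=1\}$. This surface is the union of two copies of $\C^2$, obtained by deleting one of the two lines $\{b=0,\ c=\pm1\}$. The copies meet in $\C^*\times\C$. Hence $F_2\simeq\NS^2$, and $\pi_2F_2\cong\pi_3F_2\cong\Z$.

In general, $F_d$ is equivalent to the space of strongly centered monopoles of charge $d$. This space is simply connected, and by Segal and Selby \cite{SS} its rational cohomology is nonzero exactly in the degrees $2(d-\gcd(d,i))$, $1\leq i\leq d$. For even $d$ the least positive such degree is $d$. The rational Hurewicz theorem shows that $\pi_dF_d$ is infinite.

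(iii) By Corollary~\ref{cor:knots}, the fundamental group of $\L_\lng(S^{k,0}T_{p,q})$ has rank two. That of the smooth space has rank one.

(iv) The connected sum is $S^{3,3}U$. By \cite{Se}, $\pi_j\Rat_d\cong\pi_{j+2}(\NS^2)$ for $1\leq j<d$. The map in question thus goes from $\pi_2\Rat_2\cong\Z$ to $\pi_2\Rat_3\cong\Z/2$. \qed

\end{document}
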